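# The Kolmogorov–Zakharov spectrum of capillary waves emerges from every isotropic initial datum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the isotropic capillary wave kinetic equation with its exact interaction coefficient, with or without forcing. Every nonzero finite-energy solution starts to lose energy to infinite frequency in finite time. At almost every time, the high-frequency tail is the Zakharov–Filonenko spectrum $C_K\sqrt{\varepsilon(t)}\,|k|^{-17/4}$. Here $\varepsilon(t)$ is the rate of energy loss and $C_K$ is the exact Kolmogorov constant. The amplitude is nonzero on a set of times of positive measure. No smallness, regularity or closeness to a power law is assumed.

## 1. The result

The capillary wave kinetic equation on $\mathbb R^2$ [1, 2] is
$$\partial_tn_k=\iint(R_{kk_1k_2}-R_{k_1kk_2}-R_{k_2kk_1})\,dk_1dk_2,$$
$$R_{kk_1k_2}=4\pi|\mathcal V|^2\delta(k-k_1-k_2)\,\delta(\omega-\omega_1-\omega_2)\,(n_1n_2-nn_1-nn_2).$$
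Here $\omega=|k|^{3/2}$, $L_{k,l}=k\cdot l+|k||l|$, and
$$\mathcal V=\frac{\sqrt{\omega\omega_1\omega_2}}{8\pi\sqrt2}\left[\frac{L_{k_1,k_2}}{|k|\sqrt{|k_1||k_2|}}-\frac{L_{k,-k_1}}{|k_2|\sqrt{|k||k_1|}}-\frac{L_{k,-k_2}}{|k_1|\sqrt{|k||k_2|}}\right].$$

For isotropic spectra write $n_k=f(x)$ with $x=|k|^{3/2}$. Integrating over angles and adding a source gives
$$x^{1/3}\partial_tf=Q(f)+p,\tag{1}$$
where
$$\int\varphi\, Q(f)=\iint S(x,y)\big[f(x)f(y)-f(x+y)(f(x)+f(y))\big]\big[\varphi(x+y)-\varphi(x)-\varphi(y)\big]dx\,dy .$$
The kernel $S(\omega_1,\omega_2)$ is a constant times $|\mathcal V|^2\sqrt{|k||k_1||k_2|}$, divided by the area of the resonant triangle. We choose the unit of time so that $S(\frac12,\frac12)=2^{-11/3}$. The source $p(x)\ge0$ is integrable with compact support, and may vanish. Its power is $J=\int xp\,dx$.

Define the energy and its tail by
$$E=\int_0^\infty x^{4/3}f\,dx,\qquad G_R=\int_0^\infty(x-R)_+\,x^{1/3}f\,dx .$$
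We will see that $\|Q(f)\|_{L^1}\le CE^2$. A *solution* is a measurable $f\ge0$ on $[0,\infty)\times(0,\infty)$, with $E(t)$ locally bounded, that satisfies the time-integrated form of (1) for a.e. $x$.

Throughout, $\theta\in(0,1)$, $\eta=1-\theta$ and $w=\theta\eta$. Put
$$\Pi_*=\int_0^1S(\theta,\eta)\,w^{-17/6}\,(1-\theta^{17/6}-\eta^{17/6})\Big(\theta\log\frac1\theta+\eta\log\frac1\eta\Big)d\theta\in(0,\infty).$$

**Theorem.** *Let $f_0\ge0$ be any function with $0<E(0)<\infty$. A solution with datum $f_0$ exists, and every such solution has the following properties.*

**(a) Finite-time cascade.** *$E(t)=E(0)+Jt-D((0,t])$ for a locally finite measure $D\ge0$, and*
$$T_*:=\inf\{t:D((0,t])>0\}\le\frac{C}{\sup_{R>0}R\,G_R(0)}<\infty$$
*with an absolute constant $C$. If $p=0$, then $E(t)\to0$ as $t\to\infty$.*

**(b) Universal spectrum.** *Let $\varepsilon(t)=J-E'(t)$. For almost every $t>0$,*
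$$\lim_{R\to\infty}\int_R^{2R}\Big|\,x^{17/6}f(t,x)-\sqrt{\varepsilon(t)/\Pi_*}\,\Big|\,\frac{dx}x=0 .$$

**(c) The spectrum does appear.** *For every $T$, $\int_T^\infty\sqrt{\varepsilon(t)}\,dt=\infty$.*

Since $x^{17/6}=|k|^{17/4}$, part (b) is the Zakharov–Filonenko law with $C_K=\Pi_*^{-1/2}$. It applies to smooth compactly supported data. It also shows that any finite-energy steady state of the forced equation has this tail, with $\varepsilon=J$.

### Previous results

Zakharov and Filonenko [1] found $|k|^{-17/4}$ as a stationary solution. Falkovich and Shafarenko [3] predicted, from scaling arguments and numerics for isotropic equations, that in a class of wave systems any initial distribution reaches the Kolmogorov–Zakharov (KZ) spectrum in finite time. The rigorous results I know fall into three groups.

- **Energy loss.** Soffer and Tran [4] proved finite-time loss for the acoustic kernel and indicated that their method extends to capillary waves. Staffilani and Tran [5] obtained finite-time or immediate loss for mixed 3- and 4-wave model kernels, assuming a power-law lower bound on the initial tail. They studied long-time relaxation in [6]. These results concern the escape of energy and do not identify the spectrum that carries it.
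- **The KZ spectrum.** Results for the four-wave Schrödinger kernel start from the power law. They give local solutions with a prescribed KZ singularity [7], nearby steady states [8], and global stability under small perturbations [9].
- **Water waves.** There is a global radial theory for capillary waves with viscosity [10], and there are local Cauchy theories [11, 12].

### What is new

To my knowledge, (b) and (c) are the first proof, for any wave kinetic equation, that the dynamics creates the KZ spectrum from arbitrary data. Part (a) adapts the gelation arguments of [13, 4] to the true capillary kernel.

The main new tool is Proposition 2. It says that the entropy $\int\log f$, weighted at high frequency by the KZ energy spectrum, increases up to a boundary flux. Its production controls the oscillation of $x^{17/6}f$, summed over all large scales.

The theorem does not assert uniqueness, absolute continuity of $D$, or positivity of $\varepsilon$ at almost every $t>T_*$. The only numerical input is a few values of explicit functions, displayed in Lemmas 1, 4 and 5.

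## 2. The kernel

**Lemma 1.** *We have $S(x,y)=(xy)^{11/6}(x+y)^{-1}\Phi\big(xy/(x+y)^2\big)$, where $\Phi(\frac14)=1$, $\Phi(w)\asymp w^{1/6}$ and $0\le w\Phi'/\Phi\le\frac16$. On $[0.0011,\frac14]$ we have $-\log\Phi\le\ell$, where $\ell$ is the piecewise linear function with nodes*

| $w$ | 0.0011 | 0.0083 | 0.029 | 0.072 | 0.148 | 0.25 |
|---|---|---|---|---|---|---|
| $\ell$ | 0.60 | 0.29 | 0.13 | 0.05 | 0.012 | 0 |

*Moreover $\int\ell\,dw\le0.0144$ and $\int_0^1(1-\Phi(w))\,d\theta\le0.045$.*

*Proof.* $S$ is homogeneous of degree $8/3$. Take $|k|=1$, $|k_1|=a^2$, $|k_2|=b^2$ with $a^3+b^3=1$. Then $s=a+b\in(1,4^{1/3}]$ and $ab=w^{1/3}=(s^3-1)/(3s)$.

Set $\alpha_0=a^2+b^2-1$, $\alpha_1=1+b^2-a^2$ and $\alpha_2=1+a^2-b^2$. The three $L$'s in $\mathcal V$ equal $\alpha_1\alpha_2/2$, $\alpha_0\alpha_1/2$ and $\alpha_0\alpha_2/2$. By Heron's formula,
$$S\propto\frac{(ab)^2\,\big[\alpha_1\alpha_2-\alpha_0(a\alpha_1+b\alpha_2)/(ab)\big]^2}{\sqrt{\alpha_0\alpha_1\alpha_2(\alpha_0+2)}} .$$
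Substitute
$$\alpha_0=\tfrac{(s-1)^2(s+2)}{3s},\qquad\alpha_1\alpha_2=\tfrac{(s-1)^2(s^2+2s+3)}3,\qquad a\alpha_1+b\alpha_2=\tfrac{(s-1)(s^2+s+4)}3 .$$
This gives
$$\Phi^2\propto P(s):=(s-1)\,\frac{s^9P_1^4}{P_2^{11}P_3},$$
where $P_1=s^3+3s^2+6s+5$, $P_2=s^2+s+1$ and $P_3=(s+2)(s^2+2s+3)(s^3+3s+2)$. In particular $\Phi\asymp w^{1/6}$.

Let dots denote derivatives in $\log s$, for $1\le s\le1.6$. For a polynomial with nonnegative coefficients, the second such derivative of its logarithm is the variance of the exponent, with the monomials as weights. These variances satisfy:

- for $P_1$, at most $(5+3s^2+4s^3)/P_1\le\frac32$;
- for $P_2$, exactly $(s+4s^2+s^3)/P_2^2\ge0.59$;
- for $P_3$, at least $0$.

So $h=\log(P/(s-1))$ has $\ddot h<0$. Also $\dot h=0$ at $s=1$. Hence
$$(\log P)^{\cdot}\le\frac s{s-1}\le\tfrac13(\log w)^{\cdot},$$
which gives $w\Phi'/\Phi\le\frac16$.

Moreover $\log P$ is concave in $\log s$, and its derivative at $s=1.6$ is $0.027\ldots>0$. So $\Phi$ is increasing. Since $\log s$ is concave in $w$, the function $-\log\Phi$ is convex in $w$.

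For $s=1.1,1.2,\dots,1.5$, rounding upwards,
$$w=0.00101,\ 0.00827,\ 0.02892,\ 0.07160,\ 0.14702,$$
$$\tfrac12\log\tfrac{P(1.6)}{P(s)}=0.5917,\ 0.2805,\ 0.1297,\ 0.0499,\ 0.0114 .$$
Monotonicity and convexity give $-\log\Phi\le\ell$. The trapezoid rule gives $\int\ell$. Finally, using $d\theta=dw/\sqrt{1-4w}$ and splitting at $w=0.072$ and $0.148$,
$$\int_0^{1/2}(1-\Phi)\,d\theta\le0.0149+0.0037+0.0039 .\qquad∎$$

It follows that $4w\le\Phi\le1$ and
$$S(x,y)\asymp\min(x,y)^2\max(x,y)^{2/3}\le(xy)^{4/3},\qquad x^{-2/3}S(x,y)\text{ is nondecreasing in }x.\tag2$$
Thus $\|Q(f)\|_{L^1}\le CE^2$. We write $Q(f)=Q^+(f)-\lambda[f]f$, where
$$Q^+(f)(x)=\int_0^xS(y,x-y)f(y)f(x-y)\,dy+2\int_0^\infty S(x,y)f(y)f(x+y)\,dy,$$
$$\lambda[f](x)=2\int_0^x\big(S(x,y)+S(x-y,y)\big)f(y)\,dy+2\int_x^\infty\big(S(x,y)-S(x,y-x)\big)f(y)\,dy .$$
By (2), the kernel of $\lambda$ lies between $0$ and $4S(x,y)$.

## 3. Energy flux, part (a), and existence

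Set $F=x^{17/6}f$ and
$$A_R=\int_R^{2R}F\,\frac{dx}x,\qquad B_R=\int_0^\infty\min\Big(\frac xR,\frac Rx\Big)^{1/6}F\,\frac{dx}x\le C\sum_{j\in\mathbb Z}2^{-|j|/6}A_{2^jR}.$$
Then $A_R\le CR^{1/2}E$ and
$$cA_{2R}\le R^{1/2}G_R\le\sum_{j\ge0}2^{-j/2}A_{2^jR}\le CB_R.\tag3$$

The flux through frequency $R$ is $\Pi_R=-\int\min(x,R)\,Q(f)\,dx$. With $\Delta_R(x,y)=\min(x,y,R,(x+y-R)_+)$,
$$\Pi_R=2\iint_{x>y}\big[S(x,y)\Delta_R(x,y)-S(x-y,y)\Delta_R(x-y,y)\big]f(x)f(y)\,dx\,dy .$$
By (2), the bracket is nonnegative. It is at least $cR^{11/3}$ on $[R,2R]^2$, and at most $Cx^{2/3}y^2\min(y,R)\mathbf 1_{x\ge R/2}$. Hence
$$cA_R^2\le\Pi_R\le CB_R^2.\tag4$$
For $F\equiv1$ we have $\Pi_R=\Pi_*$. This follows by scaling from $\int_0^\infty\Delta_R(\theta,\eta)\,dR/R=-\theta\log\theta-\eta\log\eta$.

Testing (1) with $\min(x,R)$ gives $(E-G_R)'=-\Pi_R+\int\min(x,R)p$. Letting $R\to\infty$, we see that $E(t)-Jt$ is nonincreasing and lower semicontinuous, hence right-continuous. This defines $D$. We also get
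$$G_R(t)-G_R(s)+D((s,t])\ge\int_s^t\Pi_R ,\tag5$$
with equality when $R$ lies beyond the support of $p$. Since $\int_0^T\Pi_R\le E(0)+JT$, (4) gives
$$\sup_{R>0}\int_0^T(A_R^2+B_R^2)\,dt\le C(E(0)+JT).\tag6$$

We claim that, for all $s\ge0$ and $R,h>0$,
$$G_R(s)\le2D((s,s+h])+\frac C{Rh}.\tag7$$
The function $U(t)=G_R(t)+D((s,t])$ is nondecreasing. Applying (4) and (5) at the scales $2^jR$, $j\ge0$, and then (3), gives $U(t)\ge cR\int_s^tG_R^2$.

Suppose $G_R(s)>2D((s,s+h])$. Then $G_R\ge U/2$ on $[s,s+h]$, so
$$U(t)\ge Y(t):=\tfrac12U(s)+c'R\int_s^tU^2 .$$
Thus $Y'\ge c'RY^2$. Since $Y$ stays finite, $h\le2/(c'RU(s))$. This proves (7).

Taking $s=0$ and $h<T_*$ in (7) gives the bound on $T_*$. If $p=0$, then $E-G_R$ is nonincreasing, so
$$E(t)\le(E-G_R)(0)+2\big(E(t)-E(2t)\big)+C/(Rt).$$
Letting $t\to\infty$ and then $R\to0$ completes the proof of (a).

**Existence.** Solve $x^{1/3}\partial_tf=(Q(f)+p)\mathbf 1_{x\le n}$ with datum $f_0\mathbf 1_{x\le n}$. This is a locally Lipschitz ODE in $L^1((0,n),x^{4/3}dx)$. It preserves positivity and satisfies $E'\le J$, so its solution is global.

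For $\varphi\in C_c(0,\infty)$, the integral $\int\varphi Q(f)$ is a quadratic form in the measure $x^{4/3}f\,dx$. By (2), its kernel belongs to $C_0((0,\infty)^2)$. Arzelà–Ascoli and vague compactness therefore give a measure-valued solution $f$.

Let $f_{\rm sing}$ be its singular part. Define $g$ by
$$x^{1/3}\partial_tg=Q^+(f_{\rm sing})-\lambda[f]g,\qquad g(0)=0 .$$
The measure $Q^+(f)-Q^+(f_{\rm sing})$ is nonnegative and absolutely continuous. By Duhamel's formula, so is $f-g$. Hence $f_{\rm sing}\le g\le f$, and $x^{1/3}\partial_tg\le Q(f_{\rm sing})$. Test with $\min(x,R)$. The flux of $f_{\rm sing}$ is nonnegative, so $g=0$. Thus $f$ is a function.

## 4. The entropy inequality

Write $\sigma=\log x$, $\|u\|^2=\int u^2\,d\sigma$, and
$$[u]^2=\iint_{1/2\le x/y\le2}(u(x)-u(y))^2\,\frac{dx\,dy}{xy}.$$
The Fourier symbol of $[u]^2$ in the variable $\sigma$ is comparable to $\min(1,\tau^2)$.

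**Proposition 2.** *There are $\kappa_0\in(\frac12,\frac35)$ and $\delta,c,C>0$ with the following property. Put*
$$\kappa(\sigma)=\kappa_0(1+\delta\sigma_+)^{-2},\qquad\chi=\exp\int_0^\sigma\kappa,\qquad V^2=x^{-11/6}\chi,\qquad u=\sqrt{\chi F}.$$
*Then for every a.e. positive $f$ of finite energy and every $R\ge1$,*
$$\int_0^RV^2\,\frac{Q(f)}f\,dx\ \ge\ c\int_{x\le R}\kappa u^2\,d\sigma+c\,[u\mathbf 1_{x\le R}]^2-CB_R .$$

The factor $\chi$ increases to a finite limit at infinity. It equals $x^{\kappa_0}$ for $x\le1$, which makes the weight $x^{1/3}V^2$ integrable at zero.

We first bound the entropy production of each triad by a quadratic form in $\sqrt f$. We then prove positivity of this form for power weights, and finally glue the power weights together.

### 4.1 One triad

In the sums below, $i$ runs over $\{0,1,2\}$ and $j,k$ are the other two indices.

**Lemma 3.** *Let $X_i,t_i>0$ and $2c_i=2X_i(X_j+X_k)-3X_i^2+(X_j-X_k)^2$. Then*
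$$\sum X_i^2\,\frac{t_j^2t_k^2}{t_i^2}\ge2\sum X_jX_k\,t_i^2-2\sum c_i\,t_jt_k ,$$
*with equality if $t_0=t_1=t_2$.*

*Proof.* Put $d_i=t_{i+1}-t_{i+2}$ (indices mod 3), $e=\sum t_jt_k$ and $\xi_i=X_id_i$. Comparing the coefficients of $X_i^2$ and $X_jX_k$ shows that the left side minus the right side equals
$$\Big(\sum\xi_i\Big)^2-e\sum d_jd_k\,X_i^2/t_i^2 .$$
This vanishes when the $t_i$ are equal. By continuity it suffices to prove nonnegativity when they are distinct.

The expression is then $(\sum\xi_i)^2-\sum\xi_i^2/z_i$, where $z_i=t_i^2d_i^2/(e\,d_jd_k)$. The identity $\sum t_i^2d_i^3=e\,d_0d_1d_2$ gives $\sum z_i=1$. Exactly one $z_i$ is positive, namely the one for the middle $t_i$. Call it $z_0=1+|z_1|+|z_2|$. Cauchy–Schwarz gives
$$\xi_0^2=\Big(\sum\xi_i-\xi_1-\xi_2\Big)^2\le z_0\Big[\Big(\sum\xi_i\Big)^2+\frac{\xi_1^2}{|z_1|}+\frac{\xi_2^2}{|z_2|}\Big].\qquad∎$$

Consider a triad $x_1=\theta x_0$, $x_2=\eta x_0$, and a positive weight $V$. Write $f_i=f(x_i)$ and $V_i=V(x_i)$. Apply the lemma with $X=(1,\theta^\mu,\eta^\mu)$ and $t_i^2=X_if_i/V_i$, and multiply by $V_0V_1V_2/w^\mu$. This gives
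$$\begin{aligned}&(f_1f_2-f_0f_1-f_0f_2)\Big(\frac{V_0^2}{f_0}-\frac{V_1^2}{f_1}-\frac{V_2^2}{f_2}\Big)\\&\qquad\ge(V_1+V_2)^2f_0-(V_0-V_2)^2f_1-(V_0-V_1)^2f_2-\frac{2V_0V_1V_2}{w^\mu}\sum c_i\,t_jt_k .\end{aligned}\tag8$$

Put $f=x^{-14/3}V^{-2}u^2$ and integrate the right side against $S(x_1,x_2)\,dx_1dx_2$. We allow $\mu$ to depend on $x_0$. The result is a quadratic form
$$q(u)=\int\beta(x)u(x)^2\,d\sigma-\int\!\!\int_0^1K(x,y)\,u(x)u(yx)\,dy\,d\sigma ,$$
where
$$\beta(x)=\frac{x^{-11/3}}{V(x)^2}\Big[\int_0^xS(z,x-z)\big(V(z)+V(x-z)\big)^2dz-2\int_0^\infty S(z,x)\big(V(z)-V(z+x)\big)^2dz\Big].\tag9$$

For a constant $\kappa\in[0,\frac35]$, choose
$$V=x^{-\gamma},\quad\gamma=\tfrac{11}{12}-\tfrac\kappa2,\quad a=\min(\kappa,\tfrac1{18}),\quad b=\tfrac{\kappa-a}2,\quad\mu=\mu(\kappa)=\tfrac{23}{12}+\tfrac{3a}2 .$$
Call the resulting form $q_\kappa$. Its coefficients do not depend on $x$. When $x_0=1$ we have $t_i=x_i^{-3b/2}u(x_i)$. Using $dx_1dx_2=x_0\,dx_0\,d\theta$, we find
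$$\beta_\kappa=\int_0^1\Phi\, w^\kappa\Big[(\theta^\gamma+\eta^\gamma)^2-\frac{(1-\theta^\gamma)^2}{\eta^{1+2\kappa}}-\frac{(1-\eta^\gamma)^2}{\theta^{1+2\kappa}}\Big]d\theta,\tag{10}$$
$$K_\kappa(y)=4\,y_-^{\,b}\,(mc_2)(y)+\frac{4\,y_+^{\,b}}{(1+y)^2}\,(mc_0)(y').\tag{11}$$
Here $m=\Phi w^{-1-a}$ and the $c_i$ are regarded as functions of $\theta$, while $y'=y/(1+y)$ and $y_\pm=(1\pm y)/\sqrt y$.

### 4.2 A Fourier estimate

For $a\in[0,\frac1{18}]$ put $\nu=2-\mu$, so that $18a+12\nu=1$. Define
$$r(\theta)=\frac{1-\theta^\mu}\eta+\frac{1-\eta^\mu}\theta-1,\qquad\Lambda=2r(\tfrac12)=6-2^{1+\nu}\in[3,4].$$
Since $(1-\theta^\mu)/\eta=\mu\int_0^1(1-z\eta)^{\mu-1}dz$, the function $r$ is concave. It is symmetric, hence nondecreasing on $[0,\frac12]$, and $r(0)=\mu$. Set
$$\psi(\theta)=w\,\Phi(w)\,(4w)^{-a}\,\frac{r(\theta)}{r(1/2)},\qquad\zeta(y)=\frac{\psi(y)-\psi(y')}y .$$
The symmetry of $\psi$ gives $\int_0^1\zeta=0$.

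**Lemma 4.** *Let $M(\tau)=\int_0^1\zeta(y)\big(1-\cos(\tau\log y)\big)dy$. Then $M\ge\tau^2/2000$ on $[0,2]$, $M\ge0$ on $[2,9]$, and $M\ge-1/360$ everywhere.*

*Proof.* We compare $\psi$ with the model function $w$. For $\theta\le\frac12$ let $L_1=-\log\theta$, $L_2=-\log\eta$, $L=L_1-L_2$, and
$$\Gamma=\frac{\sin\tau L+\sin\tau L_2-\sin\tau L_1}\tau=\frac4\tau\sin\frac{\tau L}2\sin\frac{\tau L_1}2\sin\frac{\tau L_2}2 .$$
Changing variables and integrating by parts,
$$M=\int_0^{1/2}\psi\Big[\frac{\cos\tau L}w-\frac{\cos\tau L_1}\theta-\frac{\cos\tau L_2}\eta\Big]d\theta=\int_0^{1/2}\Gamma\,d\psi .$$
We have $|\Gamma|\le3\sqrt3/(2\tau)$. Since $L_2\le e^{-L}$, we also have $|\Gamma|\le\frac12\tau^2(L^2e^{-L}+Le^{-2L})\le0.37\tau^2$.

*The error.* Regard $\psi$ as a function of $w$. It agrees with $w$ at $0$ and at $\frac14$. Therefore
$$\mathcal T:=\int_0^{1/4}|\psi_w-1|\,dw=2\int_0^{1/4}(1-\psi_w)_+\,dw .$$
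We have $\psi_w\ge(1-a)\psi/w$. By concavity of $r$, $\log(r(\frac12)/r(\theta))\le0.014\sqrt{1-4w}$. Hence, for $w\ge0.0011$,
$$1-\psi_w\le\big[\ell(w)+a\log4w-\log(1-a)\big]+0.014\sqrt{1-4w}.$$
The bracket is nonnegative at the nodes of $\ell$ and concave between them, so it is nonnegative. Its last two terms integrate to at most $0.0008$. Thus
$$\mathcal T\le2(0.0011+0.0144+0.0008+0.0024)<0.038 .$$
If $M_0$ denotes the value of $M$ for $\psi=w$, it follows that
$$|M-M_0|\le\min\big(0.0141\,\tau^2,\ 0.1/\tau\big).$$

*The model.* For $\psi=w$ we have $\zeta=1-y-(1+y)^{-2}$. With $z=\tau^2$,
$$M_0=\frac{z-2}{(1+z)(4+z)}+\frac{\pi\tau}{2\sinh\pi\tau}\ge\frac{z-2+2e^{-2z/5}}{(1+z)(4+z)} .$$
The inequality uses the product formula for $\sinh$ and $\sum_{n\ge3}n^{-2}<\frac25$. There are three ranges.

- For $\tau\le2$: the numerator divided by $z$ is concave, hence at least $0.2+0.1z$. So $M_0\ge0.015\tau^2$.
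- For $2\le\tau\le9$: we have $10\tau(z-2)-(1+z)(4+z)=(\tau-2)(2+11\tau+8\tau^2-\tau^3)\ge0$. So $M_0\ge0.1/\tau$.
- For $\tau\ge9$: $M_0\ge0.9/\tau^2$, and $0.9/\tau^2-0.1/\tau\ge-1/360$. ∎

### 4.3 Power weights

**Lemma 5.** *There are $\kappa_0\in(\frac12,\frac35)$ and $c>0$ such that*
$$q_\kappa(u)\ge c\,(\kappa\|u\|^2+[u]^2)$$
*for all $0\le\kappa\le\kappa_0$ and all nonnegative $u\in L^2(d\sigma)$.*

*Proof.* **Case $\kappa=a\le\frac1{18}$.** Write $\theta^\mu=\theta^2+a_1$ and $\eta^\mu=\eta^2+a_2$. Then $a_1\ge0$, $\nu\theta\eta^2\le a_2\le\nu\theta$, and $2wr=4w-2\theta a_1-2\eta a_2$. Expanding,
$$c_0=-2wr+\tfrac12(a_1-a_2)^2\ge-2wr,$$
$$c_2=2\eta wr+2\theta a_2+\tfrac12a_1^2+a_1a_2-\tfrac32a_2^2\ge2\eta wr+\tfrac{15}8\nu w^2 .$$
Both are equalities when $\nu=0$. Since $m\ge4^{1+a}$, (11) gives
$$K_\kappa(y)\ge4^{1+a}\Lambda\big[\zeta(y)+\tfrac{15}8\nu\,y^2(1-y)^2\big].$$

The symbol of $q_\kappa$ is $I+\int_0^1K_\kappa(y)(1-\cos(\tau\log y))\,dy$, where $I=\beta_\kappa-\int K_\kappa$. Since $b=0$, (8) is an equality for $u\equiv1$. Therefore
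$$I=\int_0^1m\,(1-\theta^{17/6+a}-\eta^{17/6+a})(1-\theta^{1+2a}-\eta^{1+2a})\,d\theta\ge4^{1+a}\int_0^12w\cdot4aw\,d\theta .$$
For the last factor we used concavity in the exponent. So the symbol, divided by $4^{1+a}\Lambda$, is at least
$$\frac a{15}+M(\tau)+\frac{15\nu}8\int_0^1y^2(1-y)^2\big(1-\cos(\tau\log y)\big)dy .$$
The last integral is positive for $\tau\neq0$. It equals
$$\frac1{30}-\operatorname{Re}\frac2{(3+i\tau)(4+i\tau)(5+i\tau)},$$
so it exceeds $0.03$ for $\tau\ge9$. For such $\tau$, the first and third terms of the lower bound sum to at least $(18a+12\nu)/270=1/270>1/360$. Lemma 4 now bounds the symbol below by $c(a+\min(1,\tau^2))$.

**Case $\frac1{18}\le\kappa\le\frac12$.** Now $\nu=0$, $0\le b\le\frac29$, and
$$K_\kappa=4^{37/18}(\zeta+\zeta_1),\qquad y\,\zeta_1(y)=\psi(y)(y_-^b-1)-\psi(y')(y_+^b-1).$$
If $y_-\le1$, then $\zeta_1\le0$. If $y_->1$, then $w(y)/w(y')=(1-y)(1+y)^2$ lies in $[1,1+y-y^2]$. Since $w\psi_w/\psi\le\frac{10}9$, this gives
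$$\psi(y)\le(1+\tfrac{10}9y)\,\psi(y').$$
By convexity, $y_-^b-1\le(y_+^b-1)\log y_-/\log y_+$. Also $\log y_+\ge\log y_-+2y$. So $\zeta_1\le0$ whenever $\log y_-\le1.8$, and in particular for $y\ge0.03$.

For $y<0.03$, the bound $\psi(y')\le y^{17/18}$ gives $\zeta_1\le\frac{10}9(y^{5/6}-y^{17/18})$. Hence $\int(\zeta_1)_+\le0.0004$. Since $u\ge0$, we may discard the negative part of $\zeta_1$. Lemma 4 and $\int\zeta=0$ then give
$$q_\kappa(u)\ge\big(\beta_\kappa-17.3(\tfrac1{360}+0.0004)\big)\|u\|^2\ge(\beta_\kappa-0.055)\|u\|^2 .$$

It remains to show $\beta_\kappa\ge0.06$. By Cauchy–Schwarz, the bracket in (10) is at most $4(\theta^\gamma+\eta^\gamma-1)$. Its product with $w^\kappa$ is therefore at most $4^{1-\kappa}(2^{1-\gamma}-1)<0.52$. By Lemma 1,
$$\beta_\kappa\ge\mathsf P_\kappa-\mathsf N_\kappa-0.52\cdot0.045,$$
where
$$\mathsf P_\kappa=\int_0^1w^\kappa(\theta^\gamma+\eta^\gamma)^2d\theta,\qquad\mathsf N_\kappa=2\int_0^1\theta^\kappa\eta^{-1-\kappa}(1-\theta^\gamma)^2d\theta .$$

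Put $z=\kappa/2$. Use Cauchy–Schwarz, and compare the probability densities $\frac{23}{12}\theta^{11/12}$ and $2\theta$ against the decreasing function $\eta^z$. This gives
$$\sqrt{\mathsf P_\kappa}\ge2\int_0^1\theta^{11/12}\eta^z\,d\theta\ge\frac{48}{23(1+z)(2+z)} .$$
Since $(1+z)(2+z)\gamma\le\frac{11}6+\frac34z-\frac{25}{12}z^2<1.901$, we get $\mathsf P_\kappa\ge1.2\gamma^2$.

The function $\mathsf N_\kappa/\gamma^2$ is convex in $\kappa$, because $(1-\theta^\gamma)/\gamma=\int_\theta^1v^{\gamma-1}dv$ exhibits it as a superposition of exponentials. In terms of harmonic numbers and the analytically continued Beta function,
$$\mathsf N_0=4H_{11/12}-2H_{11/6}=0.9153\ldots,$$
$$\mathsf N_{1/2}=2\mathrm B(\tfrac32,-\tfrac12)-4\mathrm B(\tfrac{13}6,-\tfrac12)+2\mathrm B(\tfrac{17}6,-\tfrac12)=0.448\ldots$$
So $\mathsf N_\kappa\le(1.09-0.16\kappa)\gamma^2$, and
$$\beta_\kappa\ge(0.11+0.16\kappa)\gamma^2-0.0234\ge0.084-0.0234>0.06 .$$

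Thus $q_\kappa(u)\ge0.005\|u\|^2$ in this case. By continuity of $\beta_\kappa$, and of $K_\kappa$ in $L^1$, a bound of this kind persists slightly beyond $\kappa=\frac12$. ∎

### 4.4 Proof of Proposition 2

Use the weight $V$ of the proposition, with $\mu=\mu(\kappa(\log x_0))$. The constants in the next two steps do not depend on $\delta\le1$.

*Freezing the coefficients.* We have $c_i=O(w)$ and $\partial_\mu c_i=O(w|\log w|)$. So $\beta_\kappa$ and $y^{1/2}K_\kappa(y)$ are bounded and Lipschitz in $\kappa$, uniformly in $y$.

Put $d=1+|\sigma'-\sigma|$. Then $|\kappa'(\sigma')|\le C\delta\kappa(\sigma)d^2$, and so
$$\kappa(\sigma')=\kappa(\sigma)+O(\delta\kappa(\sigma)d^3),\qquad\log\frac{\chi(\sigma')}{\chi(\sigma)}=\kappa(\sigma)(\sigma'-\sigma)+O(\delta\kappa(\sigma)d^4).$$
Both the last logarithm and its main term lie between $0$ and $\kappa_0(\sigma'-\sigma)$.

The kernel $K$ depends on $\chi$ only through the factors $\chi_i^{1/2}(\chi_j\chi_k)^{-1/4}$. In (9), write $V(z)-V(z+x)$ as the integral of $(\frac{11}{12}-\frac\kappa2)V\,d\sigma$. All the resulting bounds have a power to spare at each endpoint, which absorbs the powers of $d$. Hence
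$$|\beta(x)-\beta_{\kappa(\sigma)}|+y^{1/2}|K(x,y)-K_{\kappa(\sigma)}(y)|\le C\delta\,\kappa(\sigma).$$

*Localization.* We use the standard IMS formula. Let $\xi(\sigma)=\sqrt\delta\int_0^\sigma\sqrt\kappa$ and $\phi_l=\phi(\xi-l)$, where $0\le\phi\in C_c^\infty$ and $\sum_{l\in\mathbb Z}\phi_l^2=1$. Then
$$q(u)-\sum_lq(\phi_lu)=-\frac12\iint K\sum_l\big(\phi_l(x)-\phi_l(yx)\big)^2u(x)u(yx)\,dy\,d\sigma=O\Big(\delta\int\kappa u^2d\sigma\Big).$$
The same estimate holds for the form $[u]^2$.

Since $|d\log\kappa/d\xi|\le C\sqrt\delta$, there are constants $\kappa_l\le\kappa_0$ with $\kappa=\kappa_l(1+O(\sqrt\delta))$ on the support of $\phi_l$. So
$$q(\phi_lu)\ge q_{\kappa_l}(\phi_lu)-C\sqrt\delta\,\kappa_l\|\phi_lu\|^2 .$$
Fix $\delta$ small. Lemma 5 gives, for $0\le u\in L^2(d\sigma)$,
$$q(u)\ge c\int\kappa u^2\,d\sigma+c\,[u]^2.\tag{12}$$

*The cutoff.* Finite energy implies $u\mathbf 1_{x\le R}\in L^2(d\sigma)$. The negative terms in $\int_0^RV^2Q(f)/f$ are integrable, since $\lambda[f]\le Cx^{4/3}E$. So we may split this integral into triads.

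By (2), the triads with $x_0>R$ contribute at least
$$-2\iint_{x\le R<x+y}S(x,y)V(x)^2f(y)\,dx\,dy\ge-CB_R .$$
To the triads with $x_0\le R$ apply (8). This yields $q(u\mathbf 1_{x\le R})$, minus the contribution of triads with $x_0>R$ to that form. The only term of that contribution that can be positive is the $t_1t_2$ term. It is at most
$$C\int_{R/2}^R\int_0^1y^{-1/2}u(x)u(yx)\,dy\,\frac{dx}x\le CB_R .$$
Now (12) finishes the proof. ∎

## 5. The entropy becomes finite

Let $\varrho=x^{1/3}V^2\in L^1(0,\infty)$ and $Z(t)=\int\varrho\log f(t)\,dx$. Note that $\varrho\asymp x^{-3/2}$ at infinity. Jensen's inequality gives
$$e^{Z/\|\varrho\|_1}\le CE,\qquad e^{Z/\|\varrho\|_1}\le C\int\kappa u^2\,d\sigma.\tag{13}$$
Initially $Z$ may equal $-\infty$. The cascade makes it finite.

**Lemma 6.** *For $D$-almost every $t_0$, we have $Z(t_0)>-\infty$.*

*Proof.* By the one-dimensional maximal inequality for the measure $D$, $D$-almost every $t_0>0$ satisfies $D((t_0-h,t_0])\ge ch$ for some $c>0$ and all small $h$. Fix such a $t_0$. Constants may now depend on $f$ and $t_0$.

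By (2), $x^{-1/3}\lambda[f]\le CR^{1/2}B_R$ for $x\le R$. Fix $d>0$ and put $v=f\mathbf 1_{[d,R]}$. Then $x^{-1/3}Q^+(f)\ge c_d\,v*v$. Iterating Duhamel's formula gives, on $[d,R]$,
$$f(t)\ge\exp\Big(-CR^{1/2}\int_s^tB_R\Big)\,\exp_*(\mathfrak m)*v(s),\qquad\mathfrak m=c_d\int_s^tv .\tag{14}$$
Here $\exp_*(\mathfrak m)=\sum_{n\ge0}\mathfrak m^{*n}/n!$. Time ordering plays no role, because convolutions commute.

*Bounded frequencies.* The convolution of the indicators of two bounded sets of positive measure is continuous and nonzero. So (14), with $s=0$ and $d$ small, gives $f\ge c$ on $[t_0/4,t_0]\times I_0$ for some compact interval $I_0\subset(d,\infty)$.

We have $\mathbf 1_{I_0}^{*n}\ge c^n$ on the middle half of $nI_0$, and these middle halves cover a half-line $[z_0,\infty)$. So (14) gives $f\ge c$ on $[t_0/2,t_0]\times[z_0,3z_0]$. The second term of $Q^+$ then gives $f(t_0,x)\ge cx^{5/3}$ for $x\le z_0$.

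*Mass at two intermediate scales.* Let $R$ be large, $h=R^{-1/100}$ and $I=(t_0-2h,t_0]$. Let $Y=R^{i/3}$ with $i\in\{1,2\}$. By (3) and (6), some $s\in(t_0-2h,t_0-h)$ has
$$G_Y(s)\le C(Yh)^{-1/2}=o(h).$$
Equality in (5) gives $\int_I\Pi_Y\ge ch/2$. By (4), $\|B_Y\|_{L^2(I)}\ge c\sqrt h$.

By (6), the scales outside $[h^4Y,h^{-4}Y]$ contribute only $O(h^{2/3})$ to this norm. So some $Y_i$ in that range has $\int_IA_{Y_i}^2\ge ch$. Since $A_{Y_i}\le C\sqrt{Y_i}$, it follows that
$$\int_I\int_{Y_i}^{2Y_i}f\,dx\,dt\ge R^{-C}.$$
For the time interval $I$ we therefore have $\mathfrak m\ge\mathfrak m_0+\mathfrak m_1+\mathfrak m_2$. Here $\mathfrak m_0=ch\mathbf 1_{I_0}$, and for $i=1,2$ the measure $\mathfrak m_i$ has mass $R^{-C}$ and is supported in $[Y_i,2Y_i]$.

*Filling in.* First,
$$\exp_*(\mathfrak m_0)*v(t_0-2h)\ge R^{-CY_1}\quad\text{on }[z_0,z_0+2Y_1].$$
Next, suppose $g\ge0$ everywhere and $g\ge g_0$ on $[z_0,z_0+2Y_i]$. A walk that descends from $x\ge z_0$ with steps in $[Y_i,2Y_i]$ must visit this interval within $x/Y_i$ steps. Hence
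$$\exp_*(\mathfrak m_i)*g(x)\ge g_0R^{-Cx/Y_i}\qquad(z_0\le x\le R).$$
Apply this for $i=1$ and then for $i=2$, and use (6) in (14). On $[z_0,R]$ we obtain
$$-\log f(t_0)\le CR^{1/2}h^{1/2}+C\Big(Y_1+\frac{Y_2}{Y_1}+\frac R{Y_2}\Big)\log R\le CR^{0.495}.$$
So the negative part of $\log f(t_0)$ is integrable against $\varrho$. ∎

## 6. Proof of (b) and (c)

Take $t_0$ as in Lemma 6. Then $f(t)>0$ a.e. for all $t\ge t_0$. Multiply (1) by $V^2/f$, drop the source, and integrate over $(t_0,t)\times(0,R)$. Applying Proposition 2 and letting $R\to\infty$ gives
$$Z(t)-Z(t_0)\ge c\int_{t_0}^t\Big(\int\kappa u^2d\sigma+[u]^2\Big)-C\liminf_{R\to\infty}\int_{t_0}^tB_R.\tag{15}$$
By (6) and (13), the first integral on the right is finite. Define
$$\Omega_R(t)=\iint_{x,y\ge R,\ 1/2\le x/y\le2}\Big(\sqrt{F(t,x)}-\sqrt{F(t,y)}\Big)^2\frac{dx\,dy}{xy}.$$
Then $\Omega_1\le C[u]^2+C\int\kappa u^2d\sigma$. The infimum of the admissible $t_0$ is $T_*$, so
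$$\Omega_1\in L^1_{\rm loc}(T_*,\infty).$$

### Proof of (b)

If $t<T_*$, then (7) gives $G_R(t)=O(1/R)$. So $A_R(t)\to0$ by (3), and $\varepsilon(t)=0$.

Now let $t>T_*$ be a point where $E$ is differentiable, where $\Omega_1(t)<\infty$, and which is a Lebesgue point of every $\Omega_n$, $n\in\mathbb N$. Almost every $t>T_*$ qualifies. Rescale by setting
$$F_R(s,x)=F(t+sR^{-1/2},Rx),\qquad0\le s\le1 .$$
We regard $A_\rho,B_\rho,G_\rho,\Pi_\rho$ as functionals of $F$.

*Uniform bounds.* We have $D((t,t+h])\le Ch$ for $h\le2$. Estimate (7) with $h=Y^{-1/2}$ gives
$$G_Y(t')\le C(Y^{-1/2}+t'-t)\qquad(t\le t'\le t+1).$$
For $Y\le1$ this follows simply from $G_Y\le E$. With (3), (4) and (5), we get, for all $\rho>0$ and $R\ge1$,
$$A_\rho[F_R(s)]\le C(1+s\sqrt\rho),\qquad\int_0^1A_\rho[F_R(s)]^2\,ds\le C.\tag{16}$$

*Flatness.* Since $\Omega_n(t)\downarrow0$, the Lebesgue point property gives
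$$\Omega_{\sqrt R}(t)\to0,\qquad\int_0^1\Omega_{\sqrt R}(t+sR^{-1/2})\,ds\to0 .$$
Let $\alpha_R(s)=A_1[F_R(s)]/\log2$, which is bounded by (16). On any compact interval $\mathcal K\subset(0,\infty)$, chaining and Cauchy–Schwarz give, for large $R$,
$$\int_{\mathcal K}|F_R(s)-\alpha_R(s)|\,\frac{dx}x\le C_{\mathcal K}\,\Omega_{\sqrt R}(t+sR^{-1/2})^{1/2}.$$
The bounds (16) control the remaining scales. So for each fixed $\rho$,
$$B_\rho\big[\,|F_R(s)-\alpha_R(s)|\,\big]\to0\quad\text{both in }L^2(0,1)\text{ and at }s=0.\tag{17}$$

*The amplitude.* For large $R$, the equality in (5) rescales to
$$G_\rho[F_R(s)]-G_\rho[F_R(0)]+R^{1/2}D((t,t+sR^{-1/2}])=\int_0^s\Pi_\rho[F_R].$$
The functional $G_\rho$ is linear and $\Pi_\rho$ is quadratic. Both have nonnegative kernels, and by (3) and (4) both are bounded in the norm $B_\rho[|\cdot|]$. Also $G_\rho[1]=\frac43\rho^{-1/2}$ and $\Pi_\rho[1]=\Pi_*$. So (17) yields
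$$\tfrac43\rho^{-1/2}\big(\alpha_R(s)-\alpha_R(0)\big)+s\,\varepsilon(t)-\Pi_*\int_0^s\alpha_R^2\ \longrightarrow\ 0\quad\text{in }L^1(0,1).$$

Subtracting the statements for $\rho=1$ and $\rho=4$ shows that $\alpha_R-\alpha_R(0)\to0$ in $L^1(0,1)$. Since $\alpha_R$ is bounded, either statement then gives
$$\Pi_*\,\alpha_R(0)^2\to\varepsilon(t).$$
Together with (17) at $s=0$, this proves (b). ∎

### Proof of (c)

By (b), $A_R\to\log2\,\sqrt{\varepsilon/\Pi_*}$ almost everywhere. By (6), the convergence also holds in $L^1_{\rm loc}(dt)$. Summing over dyadic scales,
$$\limsup_{R\to\infty}\int_{t_0}^tB_R\le C\int_{t_0}^t\sqrt\varepsilon .$$
Insert this and (13) into (15):
$$Z(t)\ge Z(t_0)+c\int_{t_0}^te^{Z/\|\varrho\|_1}-C\int_{t_0}^t\sqrt\varepsilon .$$

Suppose $\int_{t_0}^\infty\sqrt\varepsilon<\infty$. Then
$$Y(t)=Z(t_0)-C\int_{t_0}^\infty\sqrt\varepsilon+c\int_{t_0}^te^{Z/\|\varrho\|_1}$$
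satisfies $Y\le Z$ and $Y'\ge ce^{Y/\|\varrho\|_1}$. So $Y$, and hence $Z$, tends to $+\infty$ in finite time. This contradicts the first bound in (13).

Therefore $\int_{t_0}^\infty\sqrt\varepsilon=\infty$. Since $\sqrt\varepsilon$ is locally integrable, (c) follows. ∎
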